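\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}

\title[Watermelons in a random environment]{The height and range of watermelons in a random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give the down-steps of a cylinder of circumference $2L$ independent exponential energies and consider the $p$-watermelon of least energy. For all $p<L$ we find the weak limits of its height and range as the number of steps tends to infinity, with an explicit scale factor $\sigma_{p,L}$. If $p/L\to\alpha\in(0,1)$, then $\sigma_{p,L}^2\sim c(\alpha)L^{-1}\log L$ with an explicit $c(\alpha)$. Without disorder the order is $L^{-1}$. This proves the predicted super-roughness of pinned line arrays for the longest wavelength of the cylinder, and gives its exact amplitude at zero temperature.
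\end{abstract}
\maketitle

\section{Introduction}

\emph{Vicious walkers} are random walkers that are not allowed to meet. Fisher~\cite{Fisher} used them to describe the domain walls of two-dimensional systems. When all walkers return to their starting points, their paths form a \emph{watermelon}. For a fixed number of paths and the uniform measure, Feierl~\cite{Feierl} obtained the limit laws of the height and the range. For Brownian paths, Nguyen and Remenik~\cite{NR} identified the squared height with the largest eigenvalue of a real Wishart matrix.

Physical domain walls are pinned by impurities~\cite{KN}, and this paper is about watermelons in their presence. Fix integers $1\le p<L$. A \emph{$p$-watermelon of length $2n$ on the cylinder of circumference $2L$} is a family of $p$ lattice paths such that
\begin{itemize}
\item for $0\le i<p$, path number $i$ leads from $(0,2i)$ to $(2n,2i)$,
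\item every step is an up-step $(1,1)$ or a down-step $(1,-1)$, and
\item no two paths ever have ordinates that are congruent modulo $2L$ at the same time.
\end{itemize}
Each down-step of the cylinder, that is, each class of down-steps modulo $(0,2L)$, carries an independent exponential energy of mean one. The \emph{ground state} is the watermelon of least total energy. It is almost surely unique, because a watermelon is determined by its down-steps. Equivalently, it is a lozenge tiling of minimal weight, where the lozenges of one orientation have independent weights.

The central prediction for such systems goes back to Cardy and Ostlund~\cite{CO} and to Toner and DiVincenzo~\cite{TD}. Without disorder, the displacement of the paths is a Gaussian free field on large scales. With disorder it should be \emph{super-rough}: the variance of a Fourier mode acquires an additional logarithm of its wavelength, so that the two-point variance grows like $\log^2r$ instead of $\log r$. The amplitude of this effect at zero temperature has been studied by simulation~\cite{ZMS,RB,PRLSW}.

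The rigorous work known to us treats other quantities. Johnston and O'Connell~\cite{JO} studied the free energy of many non-intersecting polymers. Basu, Ganguly, Hammond and Hegde~\cite{BGHH} found the order of the width of the ground state in the plane. Duits and Van Peski~\cite{DvP} solved a disordered Aztec diamond for its free energy and turning points, and they survey the predictions above. For a single polymer on a cylinder, the diffusion of the winding number was studied by Brunet~\cite{Brunet} and by Gu and Komorowski~\cite{GK}.

We analyse two parameters of the ground state:
\begin{itemize}
\item its \emph{height} $H_n$, the largest ordinate that it attains, and
\item its \emph{range} $R_n$, the largest ordinate minus the smallest one.
\end{itemize}
We show that, as $n\to\infty$,
\[
\P\{H_n\le t\sigma_{p,L}\sqrt n\}\to1-e^{-t^2},\qquad
\P\{R_n\le t\sigma_{p,L}\sqrt n\}\to\sum_{\ell\in\Z}(1-2\ell^2t^2)e^{-\ell^2t^2}.
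\]
The substance of the result is the scale factor. We give an exact formula for it for all $p$ and $L$, and we prove that
\begin{equation}\label{eq:main}
\sigma_{p,L}^2\sim c(\alpha)\,\frac{\log L}{L}\qquad\text{as $L\to\infty$ and $p/L\to\alpha\in(0,1)$},
\end{equation}
where $c(\alpha)$ is explicit and, for instance, $c(1/2)=3/(2\pi)$. See Theorems~\ref{thm:winding} and~\ref{thm:height}. Uniform watermelons have $\sigma_{p,L}^2$ of order $1/L$, and the additional $\log L$ in~\eqref{eq:main} is the super-rough logarithm. To our knowledge, this is the first determination of the super-rough order, with matching upper and lower bounds, and of its amplitude, in a lattice model with independent disorder. After division by the elastic constants the amplitude equals $1/(4\pi)$ at every slope (Remark~\ref{rem:amplitude}). Our result concerns the mode that survives on a long cylinder. We do not prove the two-point $\log^2r$ law.

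The proof rests on the exact joint law of the ground state energies for all numbers of paths and all winding numbers (Theorem~\ref{thm:law}). From it we derive their limiting covariance (Theorem~\ref{thm:cov}). Several ideas are borrowed. The law in Theorem~\ref{thm:law} is a continuous relative of the fermionic formula of Kirillov and Reshetikhin~\cite{KR}. A link between that formula and paths on a cylinder was proposed by Lam, Pylyavskyy and Sakamoto~\cite{LPS}, see also Frieden~\cite{Frieden}. The coordinates of Lemma~\ref{lem:coord} are of the Gelfand--Tsetlin type used in~\cite{GKLO}. The equations of Lemma~\ref{lem:EL} and the shape of the covariance are those of the thermodynamic Bethe ansatz, which was applied to box-ball systems in~\cite{KLO,KMP}. We use no results from these papers.

Section~\ref{sec:prelim} contains general estimates. The exact law is found in Section~\ref{sec:energy} and the covariance in Section~\ref{sec:cov}. Section~\ref{sec:winding} treats the winding number, and the last section returns to height and range.

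\section{Preliminaries}\label{sec:prelim}

To a path with ordinate $y$ at time $t$ we assign a walker at the site $(y+t)/2+1$ of the ring $\{1,\dots,L\}$. In each step a walker either \emph{rests} or \emph{jumps} to the next site. Resting at $i$ in step $t$ has energy $w_{t,i}$, and the $w_{t,i}$ are independent exponential variables of mean one. A \emph{state} is the set of occupied sites, and $[a]=\{1,\dots,a\}$. A \emph{configuration} is a sequence of steps in which the walkers never meet. For $x>0$, its \emph{cost} is its energy plus $x/L$ times the number of jumps.

Let $E_a(x)$ be the minimal cost of a configuration of $T$ steps from $[a]$ to $[a]$. Such a configuration has $LN$ jumps, where the \emph{winding number} $N$ counts the jumps from $L$ to $1$. Thus $E_a$ is concave and piecewise linear, and its slope is the optimal winding number. We have $E_0=0$ and
\[
E_L(x)=\sum_{t=1}^T\min(x,s_t),\qquad s_t=w_{t,1}+\dots+w_{t,L}.
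\]
We write $E=(E_a)$ and $(\Delta h)_a=h_{a-1}-2h_a+h_{a+1}$. Until Section~\ref{sec:winding}, constants may depend on $L$ and on a compact range of $x$.

Let $E^*_a(x;I)$ be the minimal cost on a time interval $I$ with free initial and final states. There is a $K$ such that any two states of equal size can be joined in exactly $K$ steps. Cut $[0,T]$ into intervals $I_i$ of length at least $2K$, and let $B_i$ be one plus the sum of all energies in the first $K$ and last $K$ steps of $I_i$. Reconnecting the free minimisers gives
\begin{equation}\label{eq:cut}
0\le E_a(x)-\sum_iE_a^*(x;I_i)\le\mathrm{const}\sum_iB_i .
\end{equation}

\begin{lemma}\label{lem:regen}
Let $J\subset(0,\infty)$ be compact. There are a constant $K'$ and random times $t_1<t_2<\cdots$ with the following properties. The arrays of energies between consecutive times are independent and identically distributed, and their lengths have exponential tails. For $x\in J$, every configuration of $a$ walkers on $[0,T]$ that minimises the cost for its initial and final states is in the state $[a]$ at all times $t_i\le T-K'$.
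\end{lemma}
\begin{proof}
Put $c=\min J/(L(2L+2))$. Cut the time axis into intervals of even length $K'$. Call an interval \emph{ordered} if $2ic<w_{t,i}<(2i+1)c$ for all its steps $t$ and all $i$. In an ordered interval, any step other than resting in $[a]$ costs at least $c$ more than resting in $[a]$. Two given states can be joined through $[a]$ at an excess cost that is bounded independently of $K'$. So a minimiser makes only boundedly many other steps. For large $K'$ it therefore visits $[a]$ in both halves of the interval, and between two visits it must rest. Let the $t_i$ be the midpoints of the ordered intervals.
\end{proof}

We call the pieces between consecutive times $t_i$ \emph{blocks}. By a \emph{functional} we mean a map $F(h)=\sum_{a=1}^L\int h_a\,df_a$, where the $f_a$ are finite signed measures with compact support in $(0,\infty)$. We write $(a,x)$ for the functional $h\mapsto h_a(x)$.

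We use the following facts from~\cite{BL}. A Lipschitz function $h$ of independent exponential variables satisfies $\Var h\le4\E|\nabla h|^2$. If $|\nabla h|\le1$, then $\E e^{c|h-\E h|}$ is bounded by an absolute constant, for an absolute $c>0$.

\begin{lemma}\label{lem:limits}
The limits $e_a(x)=\lim\E E_a(x)/T$ and $C(F,F')=\lim\Cov(F(E),F'(E))/T$ exist as $T\to\infty$. We have $0\le e_a\le a$ and $C((a,x),(a,x))\le4L$, and $(\Delta e)_a>0$ for $0<a<L$.
\end{lemma}
\begin{proof}
By~\eqref{eq:cut}, the mean of $E^*_a$ is additive up to a bounded error, so $\E E_a(x)=Te_a(x)+O(1)$. Resting in $[a]$ shows that $e_a\le a$. By Lemma~\ref{lem:regen}, $F(E)$ is a sum over independent blocks plus a tight error, so it obeys the central limit theorem for renewal reward processes. Since $|\nabla E_a(x)|^2\le LT$, the facts just quoted give the convergence of the second moments and the bound $4L$. In particular $C$ is the renewal reward covariance, and it is continuous in $x$.

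Next, $(\Delta E^*)_a\ge0$ on every interval. Indeed, lift minimisers with $a-1$ and $a+1$ walkers to periodic families on $\Z$, superimpose them, and sort the paths pointwise. The paths of even rank and those of odd rank form two configurations of $a$ walkers, with the same total cost as before.

Now cut time at the ends of all ordered intervals. The free minimisers can be reconnected inside these intervals, at a cost per interval that is bounded independently of $K'$. On an ordered interval, $(\Delta E^*)_a=\sum_t(w_{t,a+1}-w_{t,a})\ge cK'$. Ordered intervals have positive frequency, so a large $K'$ gives $(\Delta e)_a>0$.
\end{proof}

Let $\cG_T$ be the event that $w_{t,a}+\bigl|\sum_{t<t'\le T}(w_{t',a+1}-w_{t',a})\bigr|\le T^{3/4}$ for all $t\le T$ and $a<L$.

\begin{lemma}\label{lem:mgf}
For a functional $F$ put $Q_F(\eta)=\eta F(e)+\eta^2C(F,F)/2$. As $\eta\to0$,
\begin{align*}
\limsup_{T\to\infty}T^{-1}\log\E e^{\eta F(E)}&\le Q_F(\eta)+o(\eta^2),\\
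\liminf_{T\to\infty}T^{-1}\log\E\bigl[e^{\eta F(E)};\cG_T\bigr]&\ge Q_F(\eta)-o(\eta^2).
\end{align*}
\end{lemma}
\begin{proof}
Use~\eqref{eq:cut} with intervals of length $\ell=\lceil|\eta|^{-3/2}\rceil$, the last one possibly up to twice as long. Then $\eta F(E)$ lies between the sums of the independent variables $\eta X_i^\pm=\eta F(E^*(\cdot;I_i))\pm\mathrm{const}\,|\eta|B_i$. The mean of $X_i^\pm$ is $\ell F(e)+O(1)$, its variance is $\ell C(F,F)+o(\ell)$, and $(X_i^\pm-\E X_i^\pm)/\sqrt\ell$ has a bounded exponential moment. Since $\eta\sqrt\ell\to0$ and $|\eta|/\ell=o(\eta^2)$, we get $\log\E e^{\eta X_i^\pm}=\ell\,(Q_F(\eta)+o(\eta^2))$.

For the second claim, tilt each interval by $e^{\eta X_i^-}$. The tilted intervals are independent and have exponential moments. Their law is invariant under rotations of the ring, so the energy sums at all sites have the same mean. By Kolmogorov's inequality, the tilted probability of $\cG_T$ tends to one.
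\end{proof}

\section{Energy}\label{sec:energy}

In this section and the next, $T=mL$. We find the joint law of the functions $E_a$ by passing through positive temperature.

Let $\gamma_{t,i}>0$ and $\tau_t=\prod_i\gamma_{t,i}$. Let $S$ be the $L\times L$ matrix with $S_{i+1,i}=1$, $S_{1,L}=q$ and all other entries zero. Put
\[
M_t(q)=\diag(\gamma_{t,\cdot})+S,\qquad M(q)=M_T(q)\cdots M_1(q).
\]
Then $M=S^T+\sum_{r<T}K_rS^r$ with diagonal matrices $K_r$. As $S^L=qI$, the matrices of this form are the matrix polynomials of degree $m$ whose leading coefficient is upper unitriangular and whose constant term is lower triangular. The entries of $K_{T-1}$ are the coefficients of $q^m$ in $M_{a,a+1}$ and of $q^{m-1}$ in $M_{L,1}$, and their sum is $\sum\gamma_{t,i}$.

Let $A_a$ be the leading $a\times a$ minor of $M$, with $A_0=1$. It is monic of degree $am$. By the Cauchy--Binet formula,
\begin{equation}\label{eq:LGV}
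A_a(q)=\sum_N(-1)^{(a-1)N}Z_{a,N}\,q^N .
\end{equation}
Here $Z_{a,N}$ is the sum, over configurations from $[a]$ to $[a]$ with winding number $N$, of the product of the $\gamma_{t,i}$ over all rests. The zeros of $A_L$ are the numbers $(-1)^L\tau_t$. Let $\tilde A_a$ be the minor with rows $1,\dots,a$ and columns $1,\dots,a-1,a+1$.

\begin{lemma}\label{lem:zeros}
For $0<a<L$, the zeros $\nu^a_j$ of $A_a$ are real, simple and of sign $(-1)^a$. Moreover
\[
\frac{\tilde A_a(q)}{A_a(q)}=\sum_{j=1}^{am}\frac{\beta^a_j\,q}{q-\nu^a_j}\qquad\text{with }\beta_j^a>0 .
\]
\end{lemma}
\begin{proof}
Consider the solutions of $z_t=M_t(q)z_{t-1}$ with $z_T(i)=0$ for $i\le a$, with $z_0(i)=0$ for $i>a+1$, and with $z_0(a+1)=\delta$. For $\delta=0$ there is a non-zero solution exactly when $A_a(q)=0$. For $\delta=1$, Cramer's rule gives $z_0(a)=-\tilde A_a/A_a$.

We now solve these equations site by site. Put $g_{t,i}=\prod_{t'\le t}\gamma_{t',i}$, and read $z_s(0)$ as $qz_s(L)$. For $0\le t<T$,
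\begin{align*}
z_t(i)&=g_{t,i}z_0(i)+\sum_{0\le s<t}\frac{g_{t,i}}{g_{s+1,i}}z_s(i-1)&&(i>a),\\
z_t(i)&=-\sum_{t\le s<T}\frac{g_{t,i}}{g_{s+1,i}}z_s(i-1)&&(i\le a).
\end{align*}
The term $g_{t,a+1}\delta$ may be regarded as a summand with $s=-1$. Up to signs and positive diagonal factors, these maps are triangular matrices of ones, so all their minors are non-negative. Going once around the ring, we find that $v=(z_t(a))_{0\le t<T}$ satisfies $\mu v=Rv+\delta h$, where $\mu=(-1)^a/q$ and the matrix $(h\mid R)$ has non-negative minors. Let $\tilde R$ be the square matrix obtained from $(h\mid R)$ by doubling its first row. Its minors are non-negative too, and a Schur complement gives
\[
\frac{\det(\mu-\tilde R)}{\det(\mu-R)}=\mu\bigl(1-((\mu-R)^{-1}h)_0\bigr)=\mu\Bigl(1+\frac{\tilde A_a}{A_a}\Bigr).
\]

A square matrix with positive minors has positive simple eigenvalues, and they are interlaced by those of the matrix without its first row and column. Such matrices are dense among those with non-negative minors. For both facts see~\cite[Chapters 2 and 5]{Pinkus}. Hence the eigenvalues of $R$ are non-negative. As $A_a(0)\ne0$, the zeros of $A_a$ have sign $(-1)^a$. It also follows that the displayed function of $\mu$ maps the upper half-plane into its closure, so its poles are simple with negative residues.

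At a zero $\nu$ of $A_a$, the Desnanot--Jacobi identity shows that $A_{a-1}(\nu)A_{a+1}(\nu)$ is a multiple of $\tilde A_a(\nu)$. The zeros of $A_{a\pm1}$ have the opposite sign, so $\tilde A_a(\nu)\neq0$. Thus every zero of $A_a$ is simple and gives a pole. The expansion follows because $\tilde A_a(0)=0$ and $\deg\tilde A_a\le am$. The corresponding residue in $\mu$ is $-\beta^a_j/(\nu_j^a)^2$.
\end{proof}

Let $\Omega$ be the set of all arrays $(\nu^a_j)_{a\le L,\,j\le am}$, $(\beta^a_j)_{a<L,\,j\le am}$ with $0<(-1)^a\nu^a_1<\dots<(-1)^a\nu^a_{am}$ and $\beta^a_j>0$. On $\Omega$ put $A_a(q)=\prod_j(q-\nu^a_j)$ and
\begin{equation}\label{eq:kappa}
\kappa^a_j=-\frac{A_{a-1}(\nu^a_j)A_{a+1}(\nu^a_j)}{\nu^a_j\,\beta^a_j\,A_a'(\nu^a_j)^2},\qquad
W=\sum_{a,j}\beta^a_j+\sum_{j_1,\dots,j_{L-1}}\frac{\prod_{a=1}^{L-1}|\kappa^a_{j_a}|}{\prod_{a=1}^{L-2}\bigl(|\nu^a_{j_a}|+|\nu^{a+1}_{j_{a+1}}|\bigr)} .
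\end{equation}
The sign of $\kappa^a_j$ depends only on $a$.

\begin{lemma}\label{lem:coord}
The map $\gamma\mapsto(\nu,\beta)$ is a diffeomorphism from $\{\gamma>0:\tau_1<\dots<\tau_T\}$ onto $\Omega$. It carries $\prod d\gamma/\gamma$ to $\prod d\nu/|\nu|\prod d\beta/\beta$. Furthermore $\sum\gamma_{t,i}=W$, and
\begin{equation}\label{eq:kappabound}
\Bigl|\frac{\kappa^a_j}{\nu^a_j}\Bigr|\le\sum_{t=1}^T\frac1{\gamma_{t,a}}\prod_{t<t'\le T}\frac{\gamma_{t',a+1}}{\gamma_{t',a}} .
\end{equation}
\end{lemma}
\begin{proof}
We write $V$ for the absolute value of a Vandermonde product, and $dM$ for Lebesgue measure on the free coefficients of $M$.

\emph{From $\gamma$ to $M$.} Write $M=PM_1$ and $q_0=(-1)^L\tau_1$. The kernel of $M_1(q_0)$ is spanned by a vector $\omega$ without zero entries, which determines $\gamma_{1,\cdot}$. Since $|\det P(q_0)|=\prod_{t>1}|\tau_t-\tau_1|\ne0$, the same vector spans the kernel of $M(q_0)$. By induction, $M$ determines $\gamma$.

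A variation $\dot M=\dot PM_1+P\diag(\dot\gamma_{1,\cdot})$ can be written uniquely as $P'M_1+D$, with $P'$ of order at most $T-2$ in $S$ and $D$ diagonal. This division is a unitriangular change of coordinates. The difference $P'-\dot P$ depends only on $\dot\gamma_{1,\cdot}$, and $D\omega=P(q_0)\diag(\dot\gamma_{1,\cdot})\omega$. So $(P,\gamma_{1,\cdot})\mapsto M$ has Jacobian $\pm\det P(q_0)$, and by induction $dM=V(\nu^L)\,d\gamma$.

\emph{From $M$ to $(\nu,\beta)$.} The leading $(a+1)\times(a+1)$ submatrix of $M$ has the form
\[
\begin{pmatrix}X&q\mathbf b\\ \mathbf c&d\end{pmatrix},
\]
where $\mathbf b$ and $\mathbf c$ have degree less than $m$, and $d$ is monic of degree $m$. Let $U$ be the leading coefficient of $X$, and drop the superscript $a$. We have $X^{-1}=\sum_j\mathbf r_j\mathbf l_j/(q-\nu_j)$ with right null vectors $\mathbf r_j$ and left null vectors $\mathbf l_j$ of $X(\nu_j)$. Normalise them by $(\mathbf l_j)_a=1$, so that $(\mathbf r_j)_a=A_{a-1}(\nu_j)/A_a'(\nu_j)\ne0$. Put $\hat\beta_j=\mathbf l_j\mathbf b(\nu_j)$ and $\kappa_j=\mathbf c(\nu_j)\mathbf r_j$. Then
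\begin{equation}\label{eq:pf}
X^{-1}\mathbf b=\sum_j\frac{\mathbf r_j\hat\beta_j}{q-\nu_j},\qquad
\mathbf cX^{-1}=\sum_j\frac{\kappa_j\mathbf l_j}{q-\nu_j},
\end{equation}
and Cramer's rule gives $\beta_j=(\mathbf r_j)_a\hat\beta_j$.

Since $X^{-1}=q^{-m}U^{-1}+O(q^{-m-1})$, the block matrix $\bigl(\sum_j\mathbf r_j\mathbf l_j\nu_j^{r+r'}\bigr)_{0\le r,r'<m}$ is anti-triangular with $U^{-1}$ on the anti-diagonal. Hence the linear map $(\mathbf b,\mathbf c)\mapsto(\hat\beta,\kappa)$ has determinant $\pm1$. The function $A_{a+1}/A_a=d-q\,\mathbf cX^{-1}\mathbf b$ has residue $-\nu_j\hat\beta_j\kappa_j$ at $\nu_j$, so $\kappa_j$ agrees with~\eqref{eq:kappa}. Its polynomial part is $d$ plus terms that depend only on $X,\mathbf b,\mathbf c$. The passage from polynomial part and residues to the coefficients of $A_{a+1}$ has Jacobian $V(\nu^a)$. Thus, for fixed $X$, the data $(\beta^a,\nu^{a+1})$ determine $(\mathbf b,\mathbf c,d)$, and
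\[
d\mathbf b\,d\mathbf c\,dd=\frac{V(\nu^{a+1})}{V(\nu^a)}\,d\nu^{a+1}\prod_j\frac{d\beta^a_j}{|\nu^a_j|\beta^a_j}.
\]
We multiply these relations, starting from $dA_1=V(\nu^1)\,d\nu^1$, and use $\prod\gamma_{t,i}=\prod_j|\nu_j^L|$. This shows that our map is an injective local diffeomorphism with the stated Jacobian.

\emph{The function $W$.} Letting $q\to\infty$ in~\eqref{eq:pf} shows that the coefficient of $q^m$ in $M_{a,a+1}$ is $\sum_j\beta^a_j$. It also shows that the coefficient of $q^{m-1}$ in $M_{L,1}$ is $\sum_j\kappa_j^{L-1}(\mathbf l^{L-1}_j)_1$. The normalised left null vectors at level $a+1$ are $(-\mathbf cX^{-1},1)$, evaluated at $\nu^{a+1}_k$. Hence
\[
(\mathbf l^{a+1}_k)_1=\sum_j\frac{\kappa^a_j\,(\mathbf l^a_j)_1}{\nu^a_j-\nu^{a+1}_k},\qquad(\mathbf l^1_j)_1=1 .
\]
On iterating, all terms have the same sign, and their sum is a positive entry of $K_{T-1}$. So $\sum\gamma_{t,i}=W$.

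Over a compact subset of $\Omega$, the sum $\sum\gamma_{t,i}$ is therefore bounded, while the $\tau_t$ stay away from zero and from each other. So the map is proper. As $\Omega$ is connected, it is onto.

Finally, the last entry of $\mathbf cX^{-1}$ at $q=0$ equals $-\sum_j\kappa_j/\nu_j$. Since $M(0)$ is triangular, it also equals $M_{a+1,a}(0)/M_{a,a}(0)$, which is the right-hand side of~\eqref{eq:kappabound}.
\end{proof}

\begin{theorem}\label{thm:law}
Let $T=mL$. Then $E_a(x)=\sum_{j=1}^{am}\min(x,x^a_j)$ with random \emph{break points} $x^a_1>\dots>x^a_{am}>0$. On an extension of the probability space there are real variables $k^a_j$, $a<L$, such that $(x,k)$ has density $T!\exp(-\sum_jx^L_j)$ on the set where
\begin{align}
k^a_j&\le(\Delta E)_a(x^a_j)&&\text{for all $a<L$ and $j$},\label{eq:dom1}\\
\sum_{a=1}^{L-1}k^a_{j_a}&\ge\sum_{a=1}^{L-2}\min\bigl(x^a_{j_a},x^{a+1}_{j_{a+1}}\bigr)-\sum_{a=1}^{L-1}x^a_{j_a}&&\text{for all $j_1,\dots,j_{L-1}$},\label{eq:dom2}
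\end{align}
and density zero elsewhere. On the event $\cG_T$, all $k^a_j$ are at least $-T^{3/4}$.
\end{theorem}
\begin{proof}
Let the $\gamma_{t,i}$ be independent Gamma variables of shape $\varepsilon$. Write
\[
\gamma_{t,i}=e^{-w_{t,i}/\varepsilon},\qquad|\nu^a_j|=e^{-x^a_j/\varepsilon},\qquad|\kappa^a_j/\nu^a_j|=e^{-k^a_j/\varepsilon}.
\]
By Lemma~\ref{lem:coord}, $(x,k)$ has density $T!\,\Gamma(1+\varepsilon)^{-LT}\exp(-\sum_jx_j^L-W)$. As $\varepsilon\to0$ with $(x,k)$ fixed and generic, \eqref{eq:kappa} gives $-\varepsilon\log\beta^a_j\to(\Delta E)_a(x^a_j)-k^a_j$, where $E_a(z)$ stands for $\sum_j\min(z,x^a_j)$. Likewise, $-\varepsilon\log$ of a term of the second sum in $W$ tends to the difference of the two sides of~\eqref{eq:dom2}. So $e^{-W}$ tends almost everywhere to the indicator function of~\eqref{eq:dom1} and~\eqref{eq:dom2}.

The $w_{t,i}$ converge in law to exponential variables. By~\eqref{eq:LGV} we have $\prod_j(|q|+|\nu^a_j|)=\sum_NZ_{a,N}|q|^N$. Taking $|q|=e^{-z/\varepsilon}$, we see that the $x^a_j$ converge, jointly with $w$, to the break points of the minimal cost $E_a(z)$. These are positive, because only $N=am$ allows energy zero.

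The $k^a_j$ are tight. A lower bound follows from~\eqref{eq:kappabound}. An upper bound follows from~\eqref{eq:kappa}, since $\beta^a_j\le\sum\gamma_{t,i}$ and $|A_{a\pm1}(\nu^a_j)|\ge|A_{a\pm1}(0)|$. Any subsequential limit of $(w,x,k)$ has the asserted properties, the last one by~\eqref{eq:kappabound}.
\end{proof}

\section{Covariance}\label{sec:cov}

We first introduce the functions that appear in the answer. For $0\le a\le L$ put $\omega_a=a(L-a)$ and $y_a(x)=\omega_a/x^2$. For $1\le a\le L$ define
\[
(\cL h)_a=-h_a''-y_a(\Delta h)_a,\qquad(\cL^*u)_a=-u_a''-(\Delta(yu))_a .
\]
Here $h_0=0$, and $(yu)_b=0$ unless $0<b<L$.

The operator $\psi\mapsto-\Delta(\omega\psi)$ on functions on $\{1,\dots,L-1\}$ is symmetric for the weight $\omega$ and preserves degrees of polynomials. Its eigenfunctions are therefore the orthonormal polynomials $\psi_j$ of degree $j-1$ for this weight, which are Hahn polynomials. The eigenvalues are $j(j+1)$, for $1\le j<L$.

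\begin{definition}\label{def:u}
Let
\[
\lambda(\theta,x,s)=\tfrac12\bigl(x+s-\sqrt\Theta\bigr),\qquad\Theta=\Theta(\theta,x,s)=(x+s)^2-4\theta xs .
\]
Let $\theta_a$ have the law $\mathrm{Beta}(a,L-a)$, with $\theta_0=0$ and $\theta_L=1$, and let $s_*$ be an independent Gamma variable of shape $L$. Put
\[
\Phi_a(x,s)=\E\lambda(\theta_a,x,s),\qquad\bar e_a(x)=\E\Phi_a(x,s_*),\qquad\rho_a=-\bar e_a'',
\]
and $\langle u,u'\rangle=\sum_{b=1}^L\int_0^\infty u_bu'_b\,\rho_b\,dz$. For $1\le a\le L$ and $x>0$, define $u^{a,x}$ by
\begin{align*}
u^{a,x}_b(z)&=\sum_{j=1}^{L-1}\omega_a\psi_j(a)\psi_j(b)\,G_j(x,z)\quad(b<L),&
G_j(x,z)&=\frac{\min(x,z)^{j+1}}{(2j+1)\max(x,z)^{j}},\\
u^{a,x}_L(z)&=\Phi_a(x,z)-\bar e_a(x).
\end{align*}
\end{definition}

We have $\Phi_L(x,s)=\min(x,s)$. So $\rho_L$ is the density of $s_*$, and $\bar e_L=e_L$. For $0<a<L$,
\begin{equation}\label{eq:rho}
\rho_a(x)=\E\bigl[2s_*^2\,\theta_a(1-\theta_a)\,\Theta(\theta_a,x,s_*)^{-3/2}\bigr]>0 .
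\end{equation}

\begin{lemma}\label{lem:green}
\begin{enumerate}
\item[(i)] If $h$ is bounded, $h_L=0$, and $(\cL h)_a=0$ for $a<L$, then $h=0$.
\item[(ii)] $(\cL\Phi(\cdot,s))_a=0$ for $a<L$.
\item[(iii)] Apply $\cL$ in the variables $(a,x)$. For $a<L$ this gives $\cL u^{a,x}_b(z)=\delta_{ab}\,\delta(x-z)$.
\item[(iv)] $(\cL^*u^{a,x})_b(z)=\delta_{ab}\,\delta(z-x)$ for all $1\le a,b\le L$.
\end{enumerate}
\end{lemma}
\begin{proof}
The solutions in (i) are combinations of $\omega_a\psi_j(a)x^{j+1}$ and $\omega_a\psi_j(a)x^{-j}$, and no non-zero combination is bounded.

Differentiation shows that $x^2\lambda_{xx}+\theta(1-\theta)\lambda_{\theta\theta}=0$. For smooth $f$, two integrations by parts give
\[
\E[\theta_a(1-\theta_a)f''(\theta_a)]=\omega_a\,\E[f(\theta_{a-1})-2f(\theta_a)+f(\theta_{a+1})].
\]
This proves (ii) for $x\ne s$, and $\Phi_a$ is continuously differentiable across $x=s$.

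The function $G_j$ is the Green function of $-\partial^2+j(j+1)/x^2$, and $\sum_j\omega_a\psi_j(a)\psi_j(b)=\delta_{ab}$. With (ii), this proves (iii), and it proves (iv) for $b<L$. For $a<L$, parts (i)--(iii) show that
\[
\Phi_a(x,s)=\int_0^\infty u^{a,x}_{L-1}(z)\,y_{L-1}(z)\min(z,s)\,dz,
\]
since both sides are bounded solutions with boundary value $\min(x,s)$ at $a=L$. Differentiating twice in $s$ gives (iv) for $a<b=L$. The case $a=b=L$ is immediate.
\end{proof}

The next lemma is the step at which Theorem~\ref{thm:law} is used. It describes the typical profile of $E/T$ under a small exponential tilt. Let $F(h)=\sum_a\int h_af_a\,dx$, where the $f_a$ are smooth with compact support in $(0,\infty)$.

\begin{lemma}\label{lem:EL}
There are concave functions $e^\eta_a$, with $e^0=e$, that have the following properties.
\begin{enumerate}
\item[(i)] For all $a$ and $x$, we have $e^\eta_a(x)=e_a(x)+\eta\,C((a,x),F)+o(\eta)$ as $\eta\to0$.
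\item[(ii)] Let $I$ be an open interval with compact closure in $(0,\infty)$. Suppose that $d_b=(\Delta e^\eta)_b$ is positive on this closure for all $b<L$. Put $d_L=1$ and $Y_a=-(e_a^\eta)''/d_a$. Then on $I$ each $Y_a$ is either zero, or a positive smooth function with
\begin{equation}\label{eq:toda}
(\log Y_a)''+(\Delta\tilde Y)_a+\eta f_a=0 .
\end{equation}
Here $\tilde Y_b=Y_b$ for $0<b<L$, and $\tilde Y_b=0$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cG$ be the event that all $k^a_j\ge-T^{3/4}$, so that $\cG\supset\cG_T$. Put
\[
\Lambda(\eta)=\limsup_{T\to\infty}T^{-1}\log\E\bigl[e^{\eta F(E)};\cG\bigr].
\]
The functions $E_a/T$ are concave, increasing and $1$-Lipschitz, and they vanish at zero. So $E/T$ lies in a set that is compact for locally uniform convergence. Hence there is a point $e^\eta$ such that the limit superior is still $\Lambda(\eta)$ when we restrict $E/T$ to an arbitrary neighbourhood of $e^\eta$.

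(i) Let $F'=(a,x)$. For every real $\eta'$, the choice of $e^\eta$ gives
\[
\Lambda(\eta)+\eta'F'(e^\eta)\le\limsup_{T\to\infty}T^{-1}\log\E e^{\eta F(E)+\eta'F'(E)} .
\]
Taking $\eta=0$ and letting $\eta'\to0\pm$, we get $e^0=e$ from Lemma~\ref{lem:mgf}. Taking $\eta'=r\eta$, the same lemma gives
\[
r\eta\,\bigl(F'(e^\eta)-F'(e)\bigr)\le\eta^2\bigl(rC(F,F')+r^2C(F',F')/2\bigr)+o(\eta^2).
\]
Let $\eta\to0$ and then $r\to0\pm$.

(ii) Call a break point \emph{inner} if it lies in $I$. We first integrate out the variables $k$ on the event $\cG$, for $E/T$ close to $e^\eta$. The right-hand side of~\eqref{eq:dom2} is negative. So on $\cG$, an inequality~\eqref{eq:dom2} holds automatically as soon as one of its variables exceeds $LT^{3/4}$. The variable $k^b_j$ of an inner point may therefore range freely over the interval $(LT^{3/4},(\Delta E)_b(x^b_j)]$, and it is confined to $[-T^{3/4},(\Delta E)_b(x^b_j)]$. The upper end is of order $T$. Consequently the density of the break points on $\cG$ is
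\begin{equation}\label{eq:gibbs}
e^{o(T)}\;V_{\rm out}\;T!\,e^{-\sum_jx_j^L}\prod_{b<L}\ \prod_{x^b_j\in I}(\Delta E)_b(x^b_j).
\end{equation}
Here $V_{\rm out}$ is the volume of the remaining variables $k$, under those constraints that involve no inner point. If we move the inner points of some $E_a$ within $I$ and keep their sum, then $E$ does not change outside $I$. So $V_{\rm out}$ and $\sum_jx^L_j$ do not change either.

Let $\mu_b=-(e^\eta_b)''$, and suppose that $\mu_a(I)>0$. Choose smooth functions $v$ and $\chi\ge0$ with compact support in $I$, such that $\int v\,d\mu_a=0<\int\chi\,d\mu_a$. For small real $\vartheta$, move the points $x_j=x^a_j$ to
\[
x_j+\vartheta\,\bigl(v(x_j)-c\chi(x_j)\bigr),\qquad c=\sum_jv(x_j)\Big/\sum_j\chi(x_j).
\]
This keeps their order and their sum, and $c$ is small when $E/T$ is close to $e^\eta$. The map is injective. Indeed, the image and $c$ determine the $x_j$, each of them monotonically in $c$, and then the known sum of the $x_j$ determines them uniquely. With $J_j=1+\vartheta(v'-c\chi')(x_j)$, the Jacobian is
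\[
\prod_jJ_j\cdot\frac{\sum_j\chi(x_j)/J_j}{\sum_j\chi(x_j)},
\]
and the last factor lies between $1/2$ and $2$.

Let $\mu^\vartheta$, $e^{\eta,\vartheta}$ and $d^\vartheta$ be the objects obtained by pushing $\mu_a$ forward under $x\mapsto x+\vartheta v(x)$. The image of our map cannot contribute more than the exponential rate $\Lambda(\eta)$. Shrinking the neighbourhood of $e^\eta$ and using~\eqref{eq:gibbs}, we get
\begin{multline}\label{eq:ineq}
\int\log(1+\vartheta v')\,d\mu_a+\sum_{b<L}\Bigl(\int_I\log d_b^\vartheta\,d\mu_b^\vartheta-\int_I\log d_b\,d\mu_b\Bigr)\\
+\eta\bigl(F(e^{\eta,\vartheta})-F(e^\eta)\bigr)\le0 .
\end{multline}

The $d_b$ are Lipschitz, so all terms but the first are $O(|\vartheta|\,\|v\|_\infty)$. Using both signs of $\vartheta$, we obtain $|\int v'\,d\mu_a|\le\mathrm{const}\,\|v\|_\infty$. This bound extends to all $v$, by subtracting a multiple of $\chi$. Thus every $\mu_a$ has a density of locally bounded variation on $I$, and the $d_b$ are continuously differentiable there.

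We may now differentiate~\eqref{eq:ineq} at $\vartheta=0$, where it is an equality. The derivative of $e_a^{\eta,\vartheta}(x)$ is $\varphi(x)=\int_0^xv\,d\mu_a$, which has compact support in $I$. We find
\[
\int\Bigl(v'+v\,\frac{d_a'}{d_a}\Bigr)d\mu_a+\int\varphi\,\bigl((\Delta\tilde Y)_a+\eta f_a\bigr)dx=0 .
\]
Let $H$ be a primitive of $(\Delta\tilde Y)_a+\eta f_a$. The second integral equals $-\int vH\,d\mu_a$. As $v$ is arbitrary subject to $\int v\,d\mu_a=0$, we get $\mu_a'=(d_a'/d_a-H+\mathrm{const})\,\mu_a$. Hence $Y_a>0$ and~\eqref{eq:toda} holds. Smoothness follows from the equations.
\end{proof}

\begin{theorem}\label{thm:cov}
For all $1\le a,b\le L$ and $x,z>0$,
\[
\lim_{T\to\infty}\frac{\E E_a(x)}T=\bar e_a(x),\qquad
\lim_{T\to\infty}\frac{\Cov(E_a(x),E_b(z))}T=\langle u^{a,x},u^{b,z}\rangle .
\]
\end{theorem}
\begin{proof}
\emph{The mean.} By Lemma~\ref{lem:limits}, Lemma~\ref{lem:EL}(ii) applies with $\eta=0$ on every interval. We know that $Y_L=\rho_L$ is proportional to $x^{L-1}e^{-x}$. So~\eqref{eq:toda} for $a=L$ gives $Y_{L-1}=(L-1)/x^2$. The equations for $a=L-1,L-2,\dots$ then give $Y_a=y_a$ for all $0<a<L$. Thus $(\cL e)_a=0$ for $a<L$, and $e=\bar e$ by Lemma~\ref{lem:green}(i) and (ii).

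\emph{Linearisation.} Let $g_a(x)=C((a,x),F)$, which is bounded by Lemma~\ref{lem:limits}. We claim that
\begin{equation}\label{eq:lin}
\cL g=\rho u,\qquad\cL^*u=f
\end{equation}
on $(0,\infty)$ for some $u$. Fix an interval $I$. As $\eta\to0$, $e^\eta$ tends to $e$ locally uniformly. So for small $\eta$ all $Y_a$ are positive on $I$. With $\ell^\eta_a=\log Y_a$, the pair $(e^\eta,\ell^\eta)$ solves the system of ordinary differential equations that consists of~\eqref{eq:toda} and $(e^\eta_a)''=-Y_ad_a$.

The $Y_a$ converge weakly to their values at $\eta=0$. By~\eqref{eq:toda}, on compact subintervals each $\ell_a^\eta$ is an affine function plus a uniformly Lipschitz one. The weak convergence bounds the affine part and identifies the limit. So $\ell^\eta\to\ell^0$ uniformly, and the equations upgrade this to convergence of $(e^\eta,\ell^\eta)$ in $C^2$.

On such a subinterval, let $\delta_\eta$ be the sum of $|\eta|$ and the $C^1$ norm of $(e^\eta-e,\ell^\eta-\ell^0)$. Divided by $\delta_\eta$, these differences are bounded in $C^2$. Along a subsequence they converge in $C^1$, and $\eta/\delta_\eta\to r$. By Lemma~\ref{lem:EL}(i) the limit has the form $(rg,\hat u)$. It solves the linearised system, which reads $\cL(rg)=\rho\hat u$ and $\cL^*\hat u=rf$. If $r=0$, then $\hat u=0$, contrary to the normalisation. So~\eqref{eq:lin} holds locally with $u=\hat u/r$. Since $u=\cL g/\rho$, it holds everywhere.

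\emph{Solution.} Put $u^F=\sum_a\int u^{a,x}f_a(x)\,dx$ and $\tilde g_a(x)=\langle u^{a,x},u^F\rangle$. By Lemma~\ref{lem:green}(iii) and (iv), and directly for $a=L$, the pair $(\tilde g,u^F)$ also solves~\eqref{eq:lin}. The function $\tilde g$ is bounded, because $u^F$ is bounded, $G_j(x,z)\le z$, $0\le\Phi_a(x,z)\le z$, and $\int z\rho_b\,dz\le b$.

Suppose that $g_L=\tilde g_L$. Then $u_L=u^F_L$ by~\eqref{eq:lin}. The equation $\cL^*u=f$ determines $u_{L-1},u_{L-2},\dots$ successively from $u_L$, so $u=u^F$. Lemma~\ref{lem:green}(i) then gives $g=\tilde g$.

If $f_a=0$ for all $a<L$, then $g_L=\tilde g_L$, because $E_L$ is a sum of independent terms. By continuity of $C$, the covariance formula therefore holds for $b=L$ and all $a$. By symmetry of the covariance, this says that $g_L=\tilde g_L$ for every $F$. So $g=\tilde g$ for every $F$, which is the assertion.
\end{proof}

\section{Winding}\label{sec:winding}

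The optimal winding number is the slope of $E_a$. Its diffusion constant will be
\begin{equation}\label{eq:D}
D_{a,L}(x)=\langle\partial_xu^{a,x},\partial_xu^{a,x}\rangle
=\sum_{b=1}^{L-1}\int_0^\infty\bigl(\partial_xu_b^{a,x}(z)\bigr)^2\rho_b(z)\,dz+\Var\bigl(\partial_x\Phi_a(x,s_*)\bigr).
\end{equation}
This is a positive number, given explicitly by Definition~\ref{def:u}. We need two estimates to find its asymptotics. In both, $L\to\infty$ with $a/L\to\alpha\in(0,1)$ and $x/L\to\xi\in(0,\infty)$. From now on, constants do not depend on $L$.

\begin{lemma}\label{lem:planch}
Let $\|u\|_y^2=\sum_{b<L}\int u_b^2\,y_b\,dz$. Then
\[
\|u^{a,x}\|_y^2\le Lx,\qquad\|\partial_xu^{a,x}\|_y^2\sim\frac{\sqrt{\omega_a}}{4\pi x}\log L .
\]
\end{lemma}
\begin{proof}
Put $m_j=\omega_a\psi_j(a)^2$, so that $\sum_jm_j=1$. Orthonormality and elementary integration give
\[
\|u^{a,x}\|_y^2=\omega_ax\sum_j\frac{2m_j}{(2j+1)^3},\qquad
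\|\partial_xu^{a,x}\|_y^2=\frac{\omega_a}x\sum_jm_j\,\frac{2j^2+2j+1}{(2j+1)^3}.
\]
Consider $R(r)=\sum_jm_j/(j(j+1)+r^2)$. The product $\omega_aR(r)$ is the value at $(a,a)$ of the Green function of $-\Delta+r^2/\omega_b$ on $\{1,\dots,L-1\}$ with zero boundary values. For $r=0$ this value is $\omega_a/L$. So $R\le R(0)=1/L$, which proves the first claim.

The Green function decreases when the potential increases. For a constant potential $\mu^2$ on $\Z$, its diagonal value is $1/(\mu\sqrt{4+\mu^2})$. Since $\omega_b\le L^2/4$, we get $R(r)=O(1/(Lr))$. If $r\to\infty$ and $r=o(L)$, then the killed random walk associated with the operator dies within distance $o(L)$ of $a$ with probability tending to one. There the potential is $(1+o(1))r^2/\omega_a$, so $R(r)\sim1/(2r\sqrt{\omega_a})$. Also $R(r)\le r^{-2}$. Altogether
\[
\sum_j\frac{m_j}{\sqrt{j(j+1)}}=\frac2\pi\int_0^\infty R(r)\,dr\sim\frac{\log L}{\pi\sqrt{\omega_a}} .
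\]
Finally $(2j^2+2j+1)/(2j+1)^3=1/(4\sqrt{j(j+1)})+O(j^{-2})$, and the error term contributes $O(\omega_aR(0)/x)=O(1)$.
\end{proof}

For small $\delta>0$, let $\mathcal B$ be the box of all $(b,z)$ with $|b-a|\le\lfloor\delta L\rfloor$ and $|\log(z/x)|\le\delta$.

\begin{lemma}\label{lem:grad}
If $h$ is continuous on $\mathcal B$ and $\cL h=0$ in its interior, then $|h_a'(x)|\le C_\delta\,x^{-1}\sup_{\mathcal B}|h|$.
\end{lemma}
\begin{proof}
Put $t=\log(z/x)$ and $h=e^{t/2}H$. The equation becomes $H_{tt}-H/4+\omega_b\Delta H=0$. The part of $H$ that is odd in $t$ solves the same equation and vanishes at $t=0$. Let $r=\lfloor\delta L\rfloor$ and $A=\max(\delta^{-2},L^2/r^2)$. On $0\le t\le\delta$, the function
\[
\sup|H|\cdot\bigl((b-a)^2/r^2+At(2\delta-t)\bigr)
\]
is a supersolution that dominates the absolute value of the odd part on the boundary. The maximum principle gives $|H_t(a,0)|\le2A\delta\sup|H|$.
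\end{proof}

\begin{theorem}\label{thm:winding}
Let $0<a<L$ and $x>0$, and let $N$ be the winding number of the minimiser for $E_a(x)$. As $T\to\infty$, the variable $(N-T\bar e_a'(x))/\sqrt T$ converges weakly to a centred normal variable of variance $D_{a,L}(x)$. If $L\to\infty$ with $a/L\to\alpha\in(0,1)$ and $x/L\to\xi\in(0,\infty)$, then
\begin{equation}\label{eq:Dasy}
D_{a,L}(x)\sim\frac{\xi\sqrt{\alpha(1-\alpha)}}{2\pi\bigl((1+\xi)^2-4\alpha\xi\bigr)^{3/2}}\;\frac{\log L}L .
\end{equation}
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:regen} to a neighbourhood of $x$. The optimal winding number of a block is at most its length. It is almost surely the derivative at $x$ of the minimal cost of the block, since there is almost surely no break point at a given $x$. By dominated convergence, the renewal reward mean and variance of the winding number are the limits, as $h\to0$, of those of $(E_a(x+h)-E_a(x))/h$. By Theorem~\ref{thm:cov}, the latter are $(\bar e_a(x+h)-\bar e_a(x))/h$ and $\|u^{a,x+h}-u^{a,x}\|^2/h^2$, where $\|\cdot\|$ is the norm of $\langle\cdot,\cdot\rangle$. The difference quotients of $u^{a,x}$ are bounded and the measures $\rho_b\,dz$ are finite. So the limits are $\bar e_a'(x)$ and $D_{a,L}(x)$.

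For~\eqref{eq:Dasy}, we first show that the complement of $\mathcal B$, including the term $b=L$, contributes little. Let $\chi$ vanish on $\mathcal B$, with $\|\chi\|=1$. By Lemma~\ref{lem:green}(iii), the function $(a',x')\mapsto\langle u^{a',x'},\chi\rangle$ is annihilated by $\cL$ inside $\mathcal B$. It is bounded by $2\sqrt L$, by Theorem~\ref{thm:cov} and Lemma~\ref{lem:limits}. Lemma~\ref{lem:grad} and duality show that the complement of $\mathcal B$ contributes $O_\delta(L/x^2)=O_\delta(1/L)$ to~\eqref{eq:D}.

The same argument for the norm $\|\cdot\|_y$, with the first claim of Lemma~\ref{lem:planch}, shows that the complement of $\mathcal B$ contributes $O_\delta(1)$ to $\|\partial_xu^{a,x}\|_y^2$.

It remains to compare the weights $\rho_b$ and $y_b$ on $\mathcal B$. In~\eqref{eq:rho}, the variables $s_*/L$ and $\theta_b$ concentrate at $1$ and $b/L$. The inequality $\Theta(\theta,z,s)\ge4zs(1-\theta)$ gives uniform integrability. Hence, uniformly on $\mathcal B$ and for large $L$,
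\[
\frac{\rho_b(z)}{y_b(z)}=(1+O(\delta))\,\frac{2\xi^2}{L\,\Theta(\alpha,\xi,1)^{3/2}} .
\]
We multiply this by $\|\partial_xu^{a,x}\|_y^2\sim\sqrt{\alpha(1-\alpha)}\,\log L/(4\pi\xi)$ and let $\delta\to0$.
\end{proof}

\begin{remark}
For $L=2$, formula~\eqref{eq:D} gives $D_{1,2}(x)\sim7x/45$ as $x\to0$. This can be checked by hand. In that limit, $T/2-N$ behaves like the number of local minima in a sequence of independent uniform variables whose length is Poisson with mean $xT$. That number has variance asymptotic to $(2/45+1/9)\,xT$.
\end{remark}

\section{Height and range}

In a watermelon, half of all steps are jumps. The function $\bar e_p'$ decreases strictly from $p/L$ to $0$. So there is a unique $x_0>0$ with $\bar e_p'(x_0)=p/(2L)$, and we define
\[
\sigma_{p,L}=\frac{2L}p\sqrt{D_{p,L}(x_0)} .
\]

\begin{theorem}\label{thm:height}
Fix $1\le p<L$ and $t>0$. As $n\to\infty$, the height and the range of the ground state satisfy
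\[
\P\{H_n\le t\sigma_{p,L}\sqrt n\}\to1-e^{-t^2},\qquad
\P\{R_n\le t\sigma_{p,L}\sqrt n\}\to\sum_{\ell\in\Z}(1-2\ell^2t^2)e^{-\ell^2t^2}.
\]
If $L\to\infty$ and $p/L\to\alpha\in(0,1)$, then $\sigma_{p,L}^2\sim c(\alpha)L^{-1}\log L$, where
\[
c(\alpha)=\frac{2\xi\sqrt{\alpha(1-\alpha)}}{\pi\alpha^2\,\Theta^{3/2}},\qquad
\Theta=\frac{4(1-\alpha)}{2-\alpha},\qquad\xi=2\alpha-1+(1-\alpha)\sqrt\Theta .
\]
\end{theorem}
\begin{proof}
Let $T=2n$. We first show that the ground state minimises the cost for some random value $x^*$. Lift the initial and final states of the watermelon to increasing periodic sequences $(a_i)$ and $(b_i)$ in $\Z$, with $b_i=a_i+n$. A configuration between these states lifts to paths $X_i$ from $a_i$ to $b_{i+\ell}$, for some $\ell\in\Z$. It has $pn+L\ell$ jumps, and watermelons are the case $\ell=0$. If $X$ and $X'$ belong to $\ell+1$ and $\ell-1$, then the families $\max(X_{i-1},X_i')$ and $\min(X_i,X'_{i+1})$ both belong to $\ell$, and they have the same total energy as $X$ and $X'$. So the minimal energy is convex in $\ell$, and $x^*$ exists.

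Apply Lemma~\ref{lem:regen} to a neighbourhood $J$ of $x_0$. For $x\in J$, let $N_t(x)$ be the sum of the optimal winding numbers of the blocks completed by time $t$. It is non-increasing in $x$, whatever minimisers are chosen. With probability tending to one, the blocks and the two end pieces have length $O(\log T)$. In that case every minimiser for $x\in J$ makes $LN_t(x)+O(\log T)$ jumps up to time $t$.

By Theorem~\ref{thm:winding} and the functional limit theorem for renewal reward processes,
\[
\mathcal W_T(s)=T^{-1/2}\bigl(N_{sT}(x_0)-sT\bar e_p'(x_0)\bigr),\qquad0\le s\le1,
\]
converges to a Brownian motion of variance $D=D_{p,L}(x_0)$. Fix $r$ and let $x=x_0+r/\sqrt T$. The winding numbers of a block at $x$ and at $x_0$ differ by a variable that tends to zero in $L^2$. Kolmogorov's inequality gives
\begin{equation}\label{eq:unif}
T^{-1/2}\bigl(N_{sT}(x)-sT\bar e'_p(x_0)\bigr)=\mathcal W_T(s)-sr\rho_p(x_0)+o(1)
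\end{equation}
in probability, uniformly in $s$. By monotonicity in $x$, this also holds uniformly for bounded $r$.

The number of jumps of a minimiser is non-increasing in $x$, and at $x^*$ it equals $pn=LT\bar e_p'(x_0)$. Since $\rho_p(x_0)>0$, it follows from~\eqref{eq:unif} that $r^*=\sqrt T(x^*-x_0)$ is tight, and that $r^*\rho_p(x_0)=\mathcal W_T(1)+o(1)$. So at $x=x^*$ the right-hand side of~\eqref{eq:unif} is $\mathcal W_T(s)-s\mathcal W_T(1)+o(1)$.

The paths stay within $2L$ of each other. Each of them therefore has ordinate $(2L/p)N_t(x^*)-t+O(\log T)$ at time $t$. After division by $\sqrt n$, all paths converge to the same standard Brownian bridge, multiplied by $(2L/p)\sqrt{2D}=\sqrt2\,\sigma_{p,L}$. The maximum and the range of a standard bridge have the distribution functions $1-e^{-2u^2}$ and $\sum_\ell(1-4\ell^2u^2)e^{-2\ell^2u^2}$, see~\cite{Kennedy}. This proves the limit laws.

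As $L\to\infty$, the concave functions $\xi\mapsto\bar e_p(L\xi)/L$ converge to the strictly concave function $\lambda(\alpha,\xi,1)$. So $x_0/L$ tends to the solution of $\partial_\xi\lambda=\alpha/2$, which is the equation $\xi+1-2\alpha=(1-\alpha)\sqrt\Theta$. Together with $\Theta=(\xi+1-2\alpha)^2+4\alpha(1-\alpha)$, this gives the stated values of $\Theta$ and $\xi$. Now apply~\eqref{eq:Dasy}.
\end{proof}

\begin{remark}
For uniform watermelons on the cylinder, the largest eigenvalue of the free fermion transfer matrix gives the scale factor
\[
\sigma^2=p^{-2}\sum_{j=1}^p\cos^{-2}\Bigl(\frac\pi L\Bigl(j-\frac{p+1}2\Bigr)\Bigr).
\]
For $p=1$ this equals $1$, in agreement with~\cite{Feierl}. For $p/L\to1/2$ it is asymptotic to $8/(\pi L)$, to be compared with $3\log L/(2\pi L)$ for the ground state.
\end{remark}

\begin{remark}\label{rem:amplitude}
By Theorem~\ref{thm:cov}, the minimal cost per site and step tends to $\lambda(\alpha,\xi,1)$ as $L\to\infty$. The Legendre transform $\sup_\xi(\lambda-\xi j)$ is the ground state energy as a function of the density $\alpha$ of walkers and the density $j$ of jumps. Its Hessian $\mathcal H$ is the matrix of elastic constants. One finds $\mathcal H_{jj}=\Theta^{3/2}/(2\alpha(1-\alpha))$ and $\det\mathcal H=\xi^2/(\alpha(1-\alpha))$. So~\eqref{eq:Dasy} reads
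\[
D_{a,L}(x)\sim\frac1{4\pi}\cdot\frac{\sqrt{\det\mathcal H}}{\mathcal H_{jj}}\cdot\frac{\log L}L .
\]
The middle factor only corrects for anisotropy, and the amplitude $1/(4\pi)$ is the same at every slope. Heuristically, this is the behaviour of a displacement field $h$ with spectrum $(4\pi)^{-1}|k|^{-2}\log(1/|k|)$ in isotropic coordinates. For such a field, $2\pi(h(r)-h(0))$ has variance $\frac12\log^2r$. We therefore expect the two-point amplitude estimated in~\cite{ZMS,RB,PRLSW} to be exactly $1/2$ at zero temperature. This last statement remains a conjecture.
\end{remark}

\end{document}
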